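# Braid group actions on quantum groups are faithful, and pure Artin groups are residually nilpotent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lusztig's braid group action on the quantum group of any symmetrizable Kac–Moody algebra is faithful. We also determine the kernel of the Lu–Wang action on split simply-laced ıquantum groups. The method shows that the pure Artin group of every Coxeter system is residually torsion-free nilpotent, and that all Euclidean and all three-generator Artin groups are residually finite.

## 1. Introduction

Let $(W,S)$ be a Coxeter system of finite rank, $A=\langle\sigma_s\rangle$ its Artin group, and $P=\ker(A\to W)$ the pure Artin group. When $W$ is the Weyl group of a symmetrizable generalized Cartan matrix $C$, write $A=\mathrm{Br}(C)$.

Lusztig [Lu] constructed an action of $\mathrm{Br}(C)$ on the quantum group $U$. Lu and Wang [LW1] used reflection functors to construct analogous actions on ıquantum groups, with Lusztig's as the diagonal case. Their conjectured Kac–Moody extension was established in [LW2, Z]. These results show that the symmetries satisfy the braid relations. We determine whether they satisfy any others.

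**Theorem A.** For every symmetrizable $C$, the group $\mathrm{Br}(C)$ acts faithfully on $U$, on the direct sum of the integrable highest weight modules, and on the bosonic extension $\widehat{\mathcal A}$.

**Theorem B.** Let $C$ be connected and simply laced. The Lu–Wang action on the split ıquantum group with distinguished parameter is faithful if $C$ is not of finite type. In type ADE its kernel is the centre of $\mathrm{Br}(C)$.

**Theorem C.** For every Coxeter system, $P$ is residually torsion-free nilpotent, and residually a finite $p$-group for every prime $p$. In particular, $P$ is residually finite and bi-orderable.

**Theorem D.** The group $A$ is residually finite if $W$ is Euclidean or is the reflection group of a compact hyperbolic polygon. Consequently, every Artin group with at most three generators is residually finite.

**Previous results.** Kashiwara, Kim, Oh and Park [KKOP3] proved faithfulness on $\widehat{\mathcal A}$ in finite type, and recorded faithfulness on $U$ as unknown. Theorem C was known for pure braid groups [FR], for finite $W$ [Ma], and for special families such as right-angled groups [DK].

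Residual finiteness of $A$ was known in spherical type [CW, Di] and for further families, such as even FC type [BMP]. To my knowledge it was open in types $\tilde E_6,\tilde E_7,\tilde E_8,\tilde F_4$. For three generators, the cases left open in [J] lie in the families with labels $(3,3,\text{odd})$, $(2,\text{odd},\text{odd})$ and $(2,3,\text{even})$. The last family is treated in [Me].

A remark in [BK] asserts that some triangle Artin groups have simple commutator subgroup and so are not residually finite. This cannot be right: $[A,A]$ is infinite and maps onto the nontrivial residually finite group $[W,W]$.

We do not prove that all Artin groups are residually finite. This does not follow formally from Theorem C, since $P$ usually has infinite index.

**Method and credit.** In §§3–4 we exhibit an element of a bosonic extension with trivial stabilizer in $A$. The idea of adding a framing vertex, and of using harmonic projections of layer vectors as heights on spherical cosets, comes from OpenAI's preprint on the $K(\pi,1)$ conjecture [O]. I recall that idea from memory and use no result of [O]. Here we treat one top layer at a time, using a folding inequality for polytopes modelled on those of [BKT]. In §§5–6 an equivariant linear map transfers the result to quantum and ıquantum groups.

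## 2. Preliminaries

### 2.1 Quantum groups

We work over $\Bbbk=\mathbb Q(q^{1/2})$ with the conventions of [KKOP2]. Let $C=(c_{ij})_{i,j\in I}$, $(\alpha_i,\alpha_j)=d_ic_{ij}$ and $q_i=q^{d_i}$. The algebra $U$ has generators $e_i,f_i,K_i^{\pm1}$. Its subalgebra $\mathbf f=\langle f_i\rangle$ is graded by $|f_i|=\alpha_i$. It is a domain, being a flat deformation of an enveloping algebra.

Let $e_i'$ and $e_i^*$ be the adjoints of left and right multiplication by $f_i$ for Kashiwara's nondegenerate form on $\mathbf f$. Every $e'_i$ commutes with every $e^*_j$, and
$$e_i'(xy)=e_i'(x)y+q^{-(\alpha_i,|x|)}xe_i'(y),\qquad e_i^*(xy)=xe_i^*(y)+q^{-(\alpha_i,|y|)}e_i^*(x)y,$$
$$[e_i,x]=\frac{e_i^*(x)K_i-K_i^{-1}e_i'(x)}{q_i-q_i^{-1}}.\tag{1}$$
Lusztig's automorphism $T_i=T'_{i,-1}$ satisfies $T_if_i=-e_iK_i$, $T_ie_i=-K_i^{-1}f_i$ and $T_iK_j=K_jK_i^{-c_{ij}}$. For $j\ne i$,
$$T_if_j=\sum_{r+s=-c_{ij}}(-q_i)^sf_i^{(r)}f_jf_i^{(s)},\qquad T_ie_j=\sum_{r+s=-c_{ij}}(-q_i)^{-r}e_i^{(r)}e_je_i^{(s)}.$$
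Put $\mathbf f[i]=\ker e_i'$ and $\mathbf f[i]^*=\ker e_i^*$. We use the following standard facts; see [Lu, Ch. 38].

- **(L1)** $\mathbf f=\bigoplus_n f_i^n\,\mathbf f[i]=\bigoplus_n\mathbf f[i]^*f_i^n$.
- **(L2)** $T_i$ restricts to an algebra isomorphism $\mathbf f[i]\to\mathbf f[i]^*$. It acts on degrees by $s_i$ and preserves the form up to a nonzero scalar in each degree.
- **(L3)** $\mathbf f[i]$ is an integrable $U_{q_i}(\mathfrak{sl}_2)$-module under the adjoint action, with raising operator proportional to $e_i^*$ in each degree. Hence $(e_i^*)^nu\neq0$ if $0\ne u\in\mathbf f[i]$ is homogeneous and $n=\alpha_i^\vee(|u|)>0$.

### 2.2 The bosonic extension

The algebra $\widehat{\mathcal A}$ is generated by copies of $\mathbf f$ indexed by $m\in\mathbb Z$, which we call *layers*. Their generators $f_{i,m}$, rescaled from those of [KKOP2], satisfy for $m<n$
$$f_{i,m}f_{j,n}=q^{(-1)^{n-m+1}(\alpha_i,\alpha_j)}f_{j,n}f_{i,m}+\delta_{ij}\delta_{n,m+1}\frac{q_i}{1-q_i^2}.\tag{2}$$
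The following hold for every symmetrizable $C$, by [KKOP1, Cor. 5.4, Thm. 7.6] and [KKOP2, §3].

**(K1)** Multiplying the layers in decreasing order identifies the restricted tensor product $\bigotimes_m\mathbf f$ with $\widehat{\mathcal A}$. Write $\widehat{\mathcal A}_{\le l}$ for the product of the layers $m\le l$.

**(K2)** There are automorphisms $\widehat T_i$ that satisfy the braid relations and commute with the shift $f_{j,m}\mapsto f_{j,m+1}$. They send $f_{i,m}$ to $f_{i,m+1}$ and act as $T_i$ on each copy of $\mathbf f[i]$. Thus, for $u_m\in\mathbf f[i]$,
$$\widehat T_i\Big(\bigotimes_m f_i^{n_m}u_m\Big)=\bigotimes_m T_i(u_m)f_i^{n_{m-1}}.\tag{3}$$

**(K3)** The $\widehat T_i$ permute the global basis $\mathbf G$, which contains a homogeneous basis of each layer. Every $X\in\mathbf G$ has the form
$$X=\bigotimes_m z_m(X)+\text{lower terms},$$
with each $z_m(X)\neq0$ homogeneous. A lower term is a homogeneous tensor $\bigotimes z'_m$ with $|z_m'|\le|z_m(X)|$ coordinatewise for all $m$, and with inequality for some $m$. Put $\|X\|=\sum_m\operatorname{ht}|z_m(X)|$.

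This form of triangularity can be read off from the definition of $\mathbf G$. Reordering by (2) creates only lower terms, so the coefficients of $X$ in any maximal multidegree are bar-invariant. All non-leading coefficients lie in $q\mathbb Z[q]$.

**(K4)** If $X\in\mathbf G\cap\widehat{\mathcal A}_{\le l}$, then $z_l(\widehat T_i^{-1}X)$ is proportional to $T_i^{-1}\big((e_i^*)^nz_l(X)\big)$, where $n$ is maximal with $(e_i^*)^nz_l(X)\neq0$. This is the top-layer case of the formula for the action on the extended crystal [KKOP2, Thm. 3.7].

### 2.3 Unfoldings and the framing vertex

An *unfolding* of $(W,S)$ consists of a symmetrizable $C$, a surjection $\pi:I\to S$, and real numbers $\nu_i>0$ such that:

1. $c_{ij}=0$ for distinct $i,j$ in the same fibre.
2. For $\pi(j)=t\ne s$, we have $-\sum_{\pi(i)=s}c_{ij}\nu_i=\kappa_{st}\nu_j$. Here $\kappa_{st}=\kappa_{ts}$ equals $2\cos(\pi/m_{st})$ if $m_{st}<\infty$, and is at least $2$ otherwise.
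3. $\sigma_s\mapsto\prod_{\pi(i)=s}\sigma_i$ defines a homomorphism $A\to\mathrm{Br}(C)$.

If $A=\mathrm{Br}(C)$, the *trivial unfolding* has $\pi=\mathrm{id}$ and $\nu_i=\sqrt{d_i}$.

Every Coxeter system has an unfolding, by the following standard construction (compare [Cr, HL]). For each pair $e=\{s,t\}$, let $M_e$ be the adjacency matrix of a path with $m_{st}-1$ vertices, or the matrix $(2)$ if $m_{st}=\infty$. Let $Y_e$ be its index set and $\nu^e$ a positive eigenvector. Put
$$I=S\times\prod_eY_e,\qquad \nu_{(s,y)}=\prod_e\nu^e(y_e).$$
For $e=\{s,t\}$, let $c_{(s,y),(t,y')}=-M_e(y_e,y'_e)$ if $y$ and $y'$ agree away from $e$, and $0$ otherwise. Condition 2 is the eigenvector equation. If $m=m_{st}<\infty$, then $\pi^{-1}\{s,t\}$ is a disjoint union of two-coloured diagrams $A_{m-1}$. Both alternating products with $m$ factors are reduced expressions of its longest element, which gives condition 3.

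Fix an unfolding. Enlarge $C$ to $C^+$ by a vertex $o$ with $d_o=1$, $c_{io}=-1$ and $c_{oi}=-d_i$. Then $A$ acts on the algebras attached to $C^+$, by automorphisms $T_a$ and $\widehat T_a$.

Let $V$ be the real vector space with basis $\epsilon_s$ ($s\in S$) and $\epsilon_o$. Give it the symmetric form with diagonal entries $2$ and
$$\langle\epsilon_s,\epsilon_t\rangle=-\kappa_{st},\qquad\langle\epsilon_s,\epsilon_o\rangle=-\sum_{\pi(i)=s}\nu_i<0.$$
Define a linear map $\mathsf p$ by $\mathsf p(\alpha_i)=\nu_i\epsilon_{\pi(i)}$ and $\mathsf p(\alpha_o)=\epsilon_o$. By condition 2, it intertwines $\prod_{\pi(i)=s}s_i$ with the reflection $s$ in $\epsilon_s$.

A subset $J\subseteq S$ is *spherical* if $W_J$ is finite. Equivalently, the form is positive definite on $E_J=\operatorname{span}\{\epsilon_t:t\in J\}$. A vector $\theta\in E_J$ is *dominant* if $\langle\theta,\epsilon_t\rangle\ge0$ for all $t\in J$. Write $\sigma_w$ for the positive lift of $w\in W$, and $\Delta_J$ for that of the longest element of $W_J$.

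The subgroup $A_J$ is the Artin group of type $J$ [vdL]. For spherical $J$, each coset $aA_J$ is a lattice with finite intervals, where $b\le c$ means $b^{-1}c\in A_J^+$ [BS]. For $s\ne t$ in $J$, we have $a\sigma_s^{-1}\wedge a\sigma_t^{-1}=a\Delta_{\{s,t\}}^{-1}$.

## 3. The polytope of the top layer

Let $H\neq0$ be a finite-dimensional graded subspace of $\mathbf f$. Let $\operatorname{Pre}(H)$ be the set of degrees of the nonzero elements $e^*_{j_1}\cdots e^*_{j_k}z$, with $z\in H$ homogeneous and $k\ge0$. Equivalently,
$$\operatorname{Pre}(H)=\{\beta:(H,\mathbf f_\beta\,\mathbf f)\ne0\}.$$
For a real linear form $\phi$ on the root lattice, put $F_H(\phi)=\max\phi(\operatorname{Pre}H)$.

Given $i$, let $M\subseteq\mathbf f[i]^*$ be the smallest graded subspace with $H\subseteq\bigoplus_nMf_i^n$. Put $H^i=T_i^{-1}M\subseteq \mathbf f[i]$.

**Lemma 3.1.** Suppose $\phi(\alpha_i)\ge0$.

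(a) $F_H(s_i\phi)=F_{H^i}(\phi)$.

(b) If $H\subseteq\mathbf f[i]$, then $F_H(\phi)\le F_H(s_i\phi)$.

*Proof.* (a) Put $\psi=s_i\phi$, so $\psi(\alpha_i)\le0$. If $z=\sum_{n\le N}u_nf_i^n$ with $u_n\in\mathbf f[i]^*$, then $u_N$ is proportional to $(e_i^*)^Nz$. Subtracting the top term and repeating gives
$$M\subseteq\sum_{k,n}\big((e_i^*)^kH\big)f_i^n.$$
By the Leibniz rule, each of $\operatorname{Pre}H$ and $\operatorname{Pre}M$ is contained in the other plus $\mathbb N\alpha_i$. Hence $F_H(\psi)=F_M(\psi)$.

Next, with $x,y$ homogeneous,
$$F_{H^i}(\phi)=\max\{\phi(|x|):x,y\in\mathbf f[i],\ (H^i,xy)\ne0\}.$$
Indeed, suppose $(H^i,xy)\neq0$ with $x,y\in\mathbf f$. By (L1) we may take $y=f_i^ny'$ with $y'\in\mathbf f[i]$. Moving $f_i^n$ into $x$ does not decrease $\phi(|x|)$. We may then reduce $x$ modulo $f_i\mathbf f$, which is orthogonal to $H^i$. Symmetrically,
$$F_M(\psi)=\max\{\psi(|x|):x,y\in\mathbf f[i]^*,\ (M,xy)\ne0\}.$$
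The two maxima agree by (L2).

(b) Let $\beta\in\operatorname{Pre}H$ be the degree of $u=e^*_{j_1}\cdots e^*_{j_k}z\ne0$. Then $u\in\mathbf f[i]$. If $\alpha_i^\vee(\beta)\le0$, then $\phi(\beta)\le(s_i\phi)(\beta)$. Otherwise $s_i\beta\in\operatorname{Pre}H$ by (L3), and $\phi(\beta)=(s_i\phi)(s_i\beta)$. ∎

Until the end of §4, fix $X\in\mathbf G$ for the matrix $C^+$. For $a\in A$ and $l\in\mathbb Z$, put
$$X_a=\widehat T_a^{-1}X,\qquad x_l(a)=\mathsf p\big(|z_l(X_a)|\big),\qquad\Phi_l=\{a:X_a\in\widehat{\mathcal A}_{\le l}\}.$$
By (3), $\widehat T_i^{-1}$ preserves $\widehat{\mathcal A}_{\le l}$. For $j\neq i$, it also preserves the number of letters $f_j$ in each layer. Together with (K3), this gives
$$\Phi_l\sigma_s\subseteq\Phi_l,\qquad x_l(a\sigma_s)-x_l(a)\in\mathbb R\epsilon_s,\qquad\Phi_{l-1}=\{a\in\Phi_l:x_l(a)=0\}.\tag{4}$$

Fix $l$ and a spherical $J$, and drop the subscript $l$. For $a\in\Phi$, write $z_a=z_l(X_a)$. Let $\Pi_a\subset E_J$ be the orthogonal projection of the convex hull of
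$$\mathsf p\big(\operatorname{Pre}(\Bbbk z_a)\big)\cap\big(x(a)+E_J\big).\tag{5}$$
Its support function $G_a(\phi)=\max_{\beta\in\Pi_a}\langle\phi,\beta\rangle$ is convex on $E_J$.

**Proposition 3.2.** Let $a\in\Phi$.

(a) $G_a(w\theta)=\langle\theta,x(a\sigma_w)\rangle$ for $w\in W_J$ and dominant $\theta$.

(b) If $t\in J$, $a\sigma_t^{-1}\in\Phi$ and $\langle\phi,\epsilon_t\rangle\le0$, then $G_a(t\phi)\le G_a(\phi)$.

(c) The affine span of $\Pi_a$ is a translate of $E_{J'}$ for some $J'\subseteq J$.

(d) If $x(a)\in E_J$, then $0\in\Pi_a\subseteq\mathbb R_{\ge0}^J$. If also $x(a)\ne0$, then $\Pi_a$ contains a positive multiple of some $\epsilon_r$.

*Proof.* Every point of (5) is joined to $x(a)$ inside that set by steps parallel to basis vectors. This proves (c). The set $\operatorname{Pre}(\Bbbk z_a)$ contains $0$, and contains a simple root if $|z_a|\neq0$. This proves (d).

Let $H_a$ be the smallest graded subspace with $X_a\in H_a\otimes\widehat{\mathcal A}_{\le l-1}$. By (K3), it contains $z_a$, and all its degrees are at most $|z_a|$. Define $G_a'\ge G_a$ by using $H_a$ instead of $\Bbbk z_a$ in (5). Both functions equal $\langle\theta,x(a)\rangle$ at dominant $\theta$.

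Write
$$\widehat{\mathcal A}_{\le l}=\mathbf f[i]^*\otimes\big(\Bbbk[f_i]\otimes\widehat{\mathcal A}_{\le l-1}\big).$$
By (3), $\widehat T_i^{-1}$ is the tensor product of $T_i^{-1}$ with a bijection from the second factor onto $\widehat{\mathcal A}_{\le l-1}$. So it replaces the space $H$ by $H^i$. By (K4), it replaces the leading factor $z$ by an element of $(\Bbbk z)^i$.

Let $\chi$ be the sum of the coordinates outside $J$, a $W_J$-invariant linear form on $V$. For $N\gg0$, the values of $F_{\Bbbk z_a}$ and $F_{H_a}$ at $(\langle\phi,\cdot\rangle+N\chi)\circ\mathsf p$ are $G_a(\phi)+N\chi(x(a))$ and $G'_a(\phi)+N\chi(x(a))$.

Now apply Lemma 3.1 successively to the mutually orthogonal vertices $i\in\pi^{-1}(t)$. We have $H_{a\sigma_t}\subseteq\mathbf f[i]$ for each of them, since any one can be taken last. For $\langle\phi,\epsilon_t\rangle\ge0$ we obtain
$$G'_a(t\phi)=G'_{a\sigma_t}(\phi)\le G'_{a\sigma_t}(t\phi),\qquad G_a(t\phi)\ge G_{a\sigma_t}(\phi).\tag{6}$$
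Iterating along a reduced word for $w$ gives
$$G'_a(w\theta)=\langle\theta,x(a\sigma_w)\rangle\le G_a(w\theta).$$
Hence $G_a=G_a'$, which proves (a). Part (b) follows from the first inequality in (6). ∎

**Lemma 3.3.** Let $J$ be spherical.

(a) If $a\in\Phi_l$ and $x_l(a)\in E_J$, then $a\Delta_J\in\Phi_{l-1}$.

(b) If $b,c\in\Phi_l$ lie in one coset of $A_J$, then $b\wedge c\in\Phi_l$.

*Proof.* (a) By Proposition 3.2(a) and (d), $\langle\theta,x_l(a\Delta_J)\rangle=G_a(w_0\theta)=0$ for all dominant $\theta$. Since $x_l(a\Delta_J)\in E_J$, it is zero.

(b) First let $J=\{s,t\}$, and suppose $a\sigma_s^{-1},a\sigma_t^{-1}\in\Phi_l$. Suppose that $d=a\Delta_J^{-1}$ is not in $\Phi_l$, and take $m>l$ minimal with $d\in\Phi_m$. By (4), $0\neq x_m(d)\in E_J$. So the layer-$m$ polytope $\Pi_d$ contains a positive multiple of some $\epsilon_r$. For $w=rw_0$ and strictly dominant $\theta$, it follows that
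$$\langle\theta,x_m(d\sigma_w)\rangle=G_d(w\theta)>0.$$
But $d\sigma_w$ is $a\sigma_s^{-1}$ or $a\sigma_t^{-1}$, so $x_m(d\sigma_w)=0$. This contradiction shows $d\in\Phi_l$.

In general, consider the moves $a\mapsto a\sigma_t^{-1}$ inside the finite set $\Phi_l\cap[b\wedge c,\,b\vee c]$. By the previous paragraph and (4), they are locally confluent. By Newman's lemma, $b\vee c$ reduces to a unique terminal element. It reduces to both $b$ and $c$, so the terminal element lies below both and equals $b\wedge c$. ∎

## 4. Peak reduction

Fix $l$. Let $\mathcal P_l$ be the set of cosets $v=aA_J$ with $J$ spherical that meet $\Phi_l$, ordered by inclusion. Call $J$ the *type* of $v$. A *path* is a sequence in which consecutive terms are comparable.

Inequalities $\le$ in $V$ are coordinatewise. For spherical $J$, the inverse Gram matrix of $E_J$ has nonnegative entries. This gives a maximum principle:

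**(M)** If $y\in E_J$ is dominant, then $y\ge0$. If $y\in V$ is orthogonal to $E_J$ and its coordinates outside $J$ are nonnegative, then $y\ge0$.

The *height* $h(v)$ of $v=aA_J$ is the unique vector in $x(a)+E_J$ orthogonal to $E_J$. It is well defined by (4) and nonnegative by (M).

Order $V$ totally by coordinate sum and then lexicographically, and write $\prec$ for this order. The height $h(v)$ is determined by $J$ and its coordinates outside $J$. These coordinates lie in a finitely generated submonoid of $\mathbb R_{\geq0}$. Hence only finitely many heights lie below any given one.

Put
$$\mathcal L(v)=\{u\in\mathcal P_l:u\subseteq v,\ h(u)\prec h(v)\}.$$
Call $v$ *stable* if $\mathcal L(v)$ is empty.

**Lemma 4.1.** Let $v\in\mathcal P_l$.

(a) $\mathcal L(v)$ is empty or connected.

(b) If $u\in\mathcal P_l$, $u\subseteq v$ and $h(u)=h(v)$, then $u$ is stable if and only if $v$ is.

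*Proof.* Let $J$ be the type of $v$. For $a\in v$, write
$$x(a)-h(v)=\sum_{t\in J}y_t(a)\epsilon_t.$$
If $u\subseteq v$ has type $J'$, then $y_t$ is constant on $u$ for $t\in J\setminus J'$. Call these constants $y_t(u)$ the *coordinates of $u$*. By (M), $h(u)\ge h(v)$ if they are all nonnegative, and $h(u)\le h(v)$ if they are all nonpositive. Equality holds exactly when they all vanish. Considering cosets of type $J\setminus\{t\}$, we see that
$$v\text{ is stable}\iff x(a)\ge h(v)\text{ for all }a\in v\cap\Phi.\tag{7}$$

Let $a\in v\cap\Phi$, and let $\phi=w\theta\in E_J$ with $\theta$ dominant. Put
$$J_\theta=\{t\in J:\langle\theta,\epsilon_t\rangle=0\},\qquad u_a(\phi)=a\sigma_wA_{J_\theta}\in\mathcal P_l.$$
This coset does not depend on the choice of $w$. We have $u_a(\phi')\subseteq u_a(\phi)$ for $\phi'$ near $\phi$. By Proposition 3.2(a),
$$G_a(\phi)=\sum_{t\in J\setminus J_\theta}\langle\theta,\epsilon_t\rangle\,y_t(u_a(\phi)).\tag{8}$$
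Suppose $t\in J$, $a'=a\sigma_t^{-1}\in\Phi$ and $\langle\phi,\epsilon_t\rangle\ge0$. We may then choose $w$ with $\ell(tw)>\ell(w)$, so
$$u_{a'}(t\phi)=u_a(\phi),\qquad G_{a'}(t\phi)=G_a(\phi).\tag{9}$$

(a) If $u$ has a negative coordinate, let $u^-\supseteq u$ be the coset whose type is $J$ minus the indices of the negative coordinates of $u$. Then $u^-\in\mathcal L(v)$, and $u_1\subseteq u$ implies $u_1^-\subseteq u^-$.

The set $N_a=\{\phi:G_a(\phi)<0\}$ is convex. By (8), $u_a(\phi)^-$ is defined for $\phi\in N_a$, and its component in $\mathcal L(v)$ is locally constant in $\phi$. So a nonempty $N_a$ determines a single component $c(a)$.

Suppose $N_a\neq\emptyset$ and $a'=a\sigma_t^{-1}\in v\cap\Phi$. By Proposition 3.2(b), $N_a$ contains some $\phi$ with $\langle\phi,\epsilon_t\rangle\ge0$. Then (9) gives
$$N_{a'}\ne\emptyset,\qquad c(a')=c(a).\tag{10}$$
By Lemma 3.3(b), it follows that $c(a)=c(a\wedge b)=c(b)$ whenever $N_a$ and $N_b$ are nonempty.

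Finally, any $u\in\mathcal L(v)$ has a negative coordinate $y_t(u)$. For $a\in u\cap\Phi$, the coset $aA_{J\setminus\{t\}}$ contains $u$ and lies in $c(a)$. This proves (a).

(b) If $v$ is stable, so is $u$. We prove the converse by induction on $|J|$. Assume that $u\neq v$ is stable.

Call a pair $(a,\phi)$ with $\phi\ne0$ *good* if $u_a(\phi)$ is stable of height $h(v)$. The coset $u$ provides a good pair.

Let $(a,\phi)$ be good. By (7) and (8), $G_a(\phi)=0$ and $G_a\ge0$ near $\phi$. By convexity, $G_a\ge0$ everywhere, so $Z=\{G_a=0\}$ is a convex cone. Also all $y_t(a\sigma_w)$ are nonnegative. Hence (8) shows that $u_a(\psi)$ has height $h(v)$ for every $\psi\in Z$. By the induction hypothesis, goodness of $(a,\psi)$ is locally constant on $Z\setminus\{0\}$.

Suppose $a'=a\sigma_t^{-1}\in v\cap\Phi$. We claim that $a'$ belongs to a good pair. By (9), it suffices to show that $(a,t\phi)$ is good when $\langle\phi,\epsilon_t\rangle<0$. In this case $t\phi\in Z$, by Proposition 3.2(b).

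If $Z$ is not a line, then $Z\setminus\{0\}$ is connected, and we are done.

If $Z$ is a line, then $Z=\mathbb R\epsilon_t$, and $Z$ is the orthogonal complement of $\Pi_a$. Since $G_a\geq0$, we have $0\in\Pi_a$. Proposition 3.2(c) therefore shows that $\epsilon_t^\perp\subset E_J$ is spanned by basis vectors. Thus $t$ commutes with $J'=J\setminus\{t\}$, and
$$u_a(\phi)=a\sigma_tA_{J'},\qquad u_a(t\phi)=aA_{J'}.$$
For $b\in aA_{J'}\cap\Phi$, we have $b\sigma_t\in u_a(\phi)\cap\Phi$. Hence $y_s(b)=y_s(b\sigma_t)\ge0$ for $s\in J'$, while $y_t(b)=0$. By (7), $(a,t\phi)$ is good. This proves the claim.

Now let $b\in v\cap\Phi$. By the claim and Lemma 3.3(b), $a\wedge b$ belongs to a good pair, so $N_{a\wedge b}=\emptyset$. By (10), $N_b=\emptyset$. Thus $x(b)\ge h(v)$, and $v$ is stable. ∎

**Lemma 4.2.** Let $v_1,\dots,v_k$ be a path in $\mathcal P_l$ of constant height $\eta$. Call $u\in\mathcal P_l$ a *lower neighbour* if $h(u)\prec\eta$ and $u$ is comparable with some $v_j$. Put $S_+=\{s\in S:\langle\eta,\epsilon_s\rangle>0\}$.

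(a) Any two lower neighbours are joined by a path with all heights $\prec\eta$.

(b) If $S_+=\emptyset$ and some $v_j$ is stable, there are no lower neighbours.

*Proof.* Let $J_j$ be the type of $v_j$, and let $u\supseteq v_j$ have type $J'$. Then $\eta-h(u)\in E_{J'}$ has the same inner products with $E_{J'}$ as $\eta$. So (M) gives:

- if $J'\cap S_+=\emptyset$, then $h(u)\ge\eta$;
- if $J_j\subsetneq J'\subseteq J_j\cup S_+$, then $h(u)\prec\eta$.

Suppose $S_+=\emptyset$. The lower neighbours then form the set $\bigcup_j\mathcal L(v_j)$. By Lemma 4.1, the sets $\mathcal L(v_j)$ are either all empty, or all nonempty and connected. Consecutive ones are nested. This proves (b), and (a) in this case.

Suppose $S_+\ne\emptyset$. We show that $J_j\cup S_+$ is spherical. Let $R$ be a component of its Coxeter diagram that meets $S_+$, and let $\eta_R\geq0$ be the part of $\eta$ supported on $R$. Then
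$$\langle\eta_R,\epsilon_s\rangle\ge\langle\eta,\epsilon_s\rangle\ge0\qquad(s\in R),$$
and at least one of these numbers is positive. By Vinberg's trichotomy [Kac, Thm. 4.3, Lemma 4.5], the Gram matrix of $R$ is positive definite. The other components lie in $J_j$.

Let $v_j^+\supset v_j$ be the coset of type $J_j\cup S_+$. These cosets form a path with heights $\prec\eta$. A lower neighbour contained in $v_j$ is contained in $v_j^+$. A lower neighbour $u\supset v_j$ has some $s\in S_+$ in its type. It is joined to $v_j^+$ through the coset of type $J_j\cup\{s\}$ containing $v_j$, which has height $\prec\eta$. ∎

**Theorem 4.3.** Suppose that $X$ lies in layer $0$, and that $\beta=x_0(1)$ satisfies $\langle\beta,\epsilon_s\rangle\le0$ for all $s\in S$. Let $a\in\Phi_0$ with $x_0(a)\preceq\beta$. Then $x_0(a)=\beta$. If $\langle\beta,\epsilon_s\rangle<0$ for all $s\in S$, then $a=1$.

*Proof.* Suppose two cosets are joined in $\mathcal P_l$, and choose a path between them with least maximal height. This maximum is attained at an endpoint. Otherwise Lemma 4.2(a) would let us replace each run of maximal height by a lower path.

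A word for $a$ gives a path from $\{1\}$ to $\{a\}$ in $\mathcal P_l$ for some $l\geq0$. If $l>0$, both endpoints have height $0$, so they are joined by a path of height $0$. By Lemma 3.3(a), that path lies in $\mathcal P_{l-1}$. By descending induction, $\{1\}$ and $\{a\}$ are joined in $\mathcal P_0$.

We may take this last path to have all heights $\preceq\beta$. Since $\{1\}$ is stable, Lemma 4.2(b) shows that its height is constantly $\beta$. If all $\langle\beta,\epsilon_s\rangle$ are negative, every coset of height $\beta$ has empty type. The path is then constant, so $a=1$. ∎

**Corollary 4.4.** Let $X\in\mathbf G$ be proportional to $f_{o,0}$, and let $a\in A$.

(a) If $\|X_a\|=1$, then $a=1$.

(b) If $\widehat T_a$ multiplies each $f_{i,m}$ with $i\in I$ by a scalar, then $a=1$.

*Proof.* Every term of $X_a$ contains $f_o$ exactly once, in layer $0$. So $\|X_a\|=1$ implies $a\in\Phi_0$ and $x_0(a)=\epsilon_o$. Theorem 4.3 gives (a).

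For (b), note that $X$, and hence $X_a$, commutes up to a scalar with every $f_{i,m}$ for $i\in I$ and $m\ne0$. Let $l\ge0$ be the top layer of $X_a$. By (2), the part of $X_af_{i,l+1}$ lying in $\widehat{\mathcal A}_{\le l}$ is obtained by applying $e_i'$ in layer $l$, up to a nonzero scalar in each multidegree. This part must vanish, so $e_i'z_l(X_a)=0$ for all $i\in I$. If $l>0$, then $z_l(X_a)$ does not involve $f_o$ and must be a scalar, a contradiction.

Thus $l=0$. Symmetrically, the bottom layer is $0$ and $e_i^*z_0(X_a)=0$ for all $i\in I$. So $z_0(X_a)$ is orthogonal to every monomial that begins or ends with a letter other than $f_o$. It is therefore proportional to $f_o$, and (a) applies. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** Let $R$ be an $\mathbb N$-filtered algebra whose associated graded algebra is a domain. Suppose we have automorphisms $\tau_i$ of $R$ and linear maps $\iota_m:\mathbf f\to R$ with $\iota_m(1)=1$ and $\deg\iota_m(z)=\operatorname{ht}|z|$ for homogeneous $z\neq0$. Suppose also that, for $u\in\mathbf f[i]$ and $u'\in\mathbf f[i]^*$,
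$$\iota_m(f_i^nu)=\iota_m(f_i^n)\iota_m(u),\qquad\iota_m(u'f_i^n)=\iota_m(u')\iota_m(f_i^n),$$
$$\tau_i\iota_m(u)=\iota_m(T_iu),\qquad\tau_i\iota_m(f_i^n)=\iota_{m+1}(f_i^n).$$
Then the linear map $\operatorname{ev}:\widehat{\mathcal A}\to R$ defined by
$$\operatorname{ev}\Big(\bigotimes_mz_m\Big)=\cdots\iota_1(z_1)\,\iota_0(z_0)\,\iota_{-1}(z_{-1})\cdots$$
satisfies $\operatorname{ev}\circ\widehat T_i=\tau_i\circ\operatorname{ev}$. Moreover, $\deg\operatorname{ev}(X)=\|X\|$ for $X\in\mathbf G$.

*Proof.* The first assertion follows from (3) by regrouping the factors. For the second, the leading term in (K3) maps to an element of degree exactly $\|X\|$, because $\operatorname{gr}R$ is a domain. The lower terms map to smaller degree. ∎

Filter $U$ by $\deg e_i=\deg f_i=1$ and $\deg K_i^{\pm1}=0$. Then $\operatorname{gr}U$ is a skew Laurent extension of $U^-\otimes U^+$. The latter is the algebra $\mathbf f$ for $C\oplus C$, so $\operatorname{gr}U$ is a domain.

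The formulas
$$D(f_j)=-e_jK_j,\qquad D(e_j)=-K_j^{-1}f_j,\qquad D(K_j)=K_j^{-1}$$
respect the defining relations and define a degree-preserving automorphism of $U$.

We check that $D$ commutes with $T_i$. This is clear on the $K_j$. It is also clear on the subalgebra generated by $e_i,f_i,K_i^{\pm1}$, where $D=T_i$. For $j\ne i$ and $n=-c_{ij}$,
$$DT_i(f_j)=(-1)^{n+1}q_i^{-n}\sum_{r+s=n}(-q_i)^se_i^{(r)}e_je_i^{(s)}K_jK_i^n=-T_i(e_jK_j)=T_iD(f_j).$$
The identity on $e_j$ follows by applying the anti-automorphism $e_k\leftrightarrow f_k$, $K_k\mapsto K_k^{-1}$, $q\mapsto q^{-1}$, which commutes with both maps.

Lemma 5.1 therefore applies with $\tau_i=T_i$ and $\iota_m=D^m|_{\mathbf f}$. Using it for $C^+$, together with Corollary 4.4(a), we obtain for every unfolding
$$T_a(f_o)\in\Bbbk f_o\ \Longrightarrow\ a=1.\tag{11}$$

Now take the trivial unfolding. Corollary 4.4(b) gives faithfulness on the bosonic extension of $C$.

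Suppose $T_a$ is the identity on the quantum group of $C$. Then $\operatorname{ev}(\widehat T_af_{j,0})=f_j$ has degree one. By Lemma 5.1,
$$\widehat T_af_{j,0}=cf_{k,m}+c',\qquad cD^m(f_k)+c'=f_j$$
for some $k,m$ and scalars $c,c'$. The element $D^m(f_k)$ is proportional to $f_kK_k^{-m}$ for even $m$, and to $e_kK_k^m$ for odd $m$. Hence $\widehat T_af_{j,0}=f_{j,0}$. Since $\widehat T_a$ commutes with the shift, Corollary 4.4(b) gives $a=1$.

The braid group acts on every integrable module, with $a(uv)=T_a(u)\,a(v)$ [Lu, 37.1.2, 39.4.3]. Faithfulness on the sum of the integrable highest weight modules $V(\lambda)$ thus follows from the next standard lemma.

**Lemma 5.2.** No nonzero $u\in U$ annihilates every $V(\lambda)$.

*Proof.* Write $u=\sum_ky_kx_k$, with $0\ne y_k\in U^-U^0$ and linearly independent homogeneous $x_k\in U^+$. Let $x_1$ have minimal height, and let $\gamma$ be its degree. For sufficiently dominant $\lambda$, the pairing $U^+_\gamma\times V(\lambda)_{\lambda-\gamma}\to\Bbbk v_\lambda$ is perfect. So some $v$ satisfies $x_kv=\delta_{k1}v_\lambda$ for all $k$. Then $uv=y_1v_\lambda$. This is nonzero for some such $\lambda$, because these weights give a Zariski dense set of characters of $U^0$. ∎

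This completes the proof of Theorem A.

## 6. Proof of Theorem B

Let $C$ be simply laced. At the distinguished parameter of [LW1, §7], the split ıquantum group $U^\imath$ has generators $B_i$. They commute when $c_{ij}=0$, and
$$B_i^2B_j-(q+q^{-1})B_iB_jB_i+B_jB_i^2=-q^{-1}B_j\qquad(c_{ij}=-1).$$
Let $\tau_i$ be the inverse of the Lu–Wang automorphism. It sends $B_j$ to $B_iB_j-qB_jB_i$ if $c_{ij}=-1$, and fixes the other generators. The $\tau_i$ satisfy the braid relations [LW1, LW2, Z]. Passing to inverses only twists the action by an automorphism of $\mathrm{Br}(C)$.

We use a star-product model of the kind found in [KY, CLPRW]. Put $c=(q^3-q)^{-1}$, and define operators on $\mathbf f$ by
$$L_jz=f_jz+ce_j'z,\qquad R_jz=zf_j+ce_j^*z.$$
The Leibniz rules and the Serre relations show that the $L_j$ satisfy the relations of $U^\imath$ and commute with all $R_k$.

The resulting map $U^\imath\to\mathbf f$, $x\mapsto x\cdot1$, is surjective on associated graded spaces. Since $\operatorname{gr}U^\imath$ is a quotient of $\mathbf f$, the map is bijective and $\operatorname{gr}U^\imath\cong\mathbf f$. Its inverse $\iota$ satisfies
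$$\iota(L_jz)=B_j\iota(z),\qquad\iota(R_jz)=\iota(z)B_j.$$

We verify the hypotheses of Lemma 5.1 with every $\iota_m=\iota$. For $u\in\mathbf f[i]$, we have $L_i(f_i^nu)=L_i(f_i^n)u$, and symmetrically for $R_i$. This gives the two product identities. The element $\iota(f_i^n)$ is a polynomial in $B_i$, so $\tau_i$ fixes it. It remains to prove
$$\tau_i\iota(u)=\iota(T_iu)\qquad(u\in\mathbf f[i]),\tag{12}$$
an algebraic counterpart of the reflection functor formula of [LW1, §4].

Let $u$ be homogeneous, $u'=T_iu$ and $n=-(\alpha_i,|u|)$. For $j\ne i$, we have $R_ju\in\mathbf f[i]$ and
$$T_i(R_ju)=\begin{cases}R_ju'&c_{ij}=0,\\(R_jR_i-qR_iR_j)u'&c_{ij}=-1.\end{cases}\tag{13}$$
Indeed, after expansion these identities become $T_ie_j^*u=e_j^*u'$ and $T_ie_j^*u=-qc\,e_i^*e_j^*u'$, respectively. In each, both sides obey the same twisted Leibniz rule in $u$. The algebra $\mathbf f[i]$ is generated by the $f_k$ with $k\ne i$ and the $g_k=f_kf_i-qf_if_k$ with $c_{ik}=-1$. Both sides take the value $\delta_{jk}$ on $f_k$ and $0$ on $g_k$.

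Put $\partial u=uf_i-q^nf_iu\in\mathbf f[i]$. From (1) and the formulas for $T_i$,
$$T_i(\partial u)=-cq^ne_i'u',\qquad c\,T_i(e_i^*u)=u'f_i-q^nf_iu'.$$
Since $R_iu-q^nL_iu=\partial u+ce_i^*u$, we obtain
$$T_i(R_iu-q^nL_iu)=R_iu'-q^nL_iu'.\tag{14}$$

Suppose (12) holds up to the height of $u$. By (13) and (14), it then holds for $uf_j$ and $\partial u$. Such elements span $\mathbf f[i]$ in the next height, since $ug_k=\partial(uf_k)-q(\partial u)f_k$. So (12) follows by induction.

Now suppose $\tau_a=\mathrm{id}$. Lemma 5.1 gives $\widehat T_af_{j,0}=f_{j,m_j}$ for some integers $m_j$. For adjacent $i,j$, the elements $f_{i,m}$ and $f_{j,m'}$ commute up to a scalar exactly when $m\ne m'$. As $C$ is connected, $\widehat T_a$ is the $m$-th power of the shift for some $m$. Replacing $a$ by its inverse, assume $m\ge0$.

If $C$ is not of finite type, there is $0\ne\gamma\in\mathbb N^I$ with $(\gamma,\alpha_i)\le0$ for all $i$ [Kac, Thm. 4.3]. Choose $X\in\mathbf G$ of degree $\gamma$ in layer $0$. If $m>0$, then $a\in\Phi_0$ and $x_0(a)=0$, contradicting Theorem 4.3. So $m=0$, and $a=1$ by Theorem A.

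In finite type, $a$ is central by Theorem A, since the shift commutes with every $\widehat T_i$. Conversely, the centre is generated by $\Delta$ if $w_0=-1$, and by $\Delta^2$ otherwise [BS]. We have $\widehat T_\Delta f_{j,m}=f_{j^*,m+1}$, where $\alpha_{j^*}=-w_0\alpha_j$ (see [KKOP3, §3]). Applying $\operatorname{ev}$ shows that the centre acts trivially. ∎

## 7. Proof of Theorem C

Choose an unfolding, and consider the modules $V(\lambda)$ for $C^+$. The braid operators preserve their $\mathbb Z[q^{\pm1}]$-forms, whose weight spaces are free of finite rank.

At $q=1$, the operator $\sigma_i^2$ acts on the weight $\mu$ space by $(-1)^{\alpha_i^\vee(\mu)}$ [Lu, 5.2.2]. The group $P$ is the normal closure of the $\sigma_s^2$. So each $a\in P$ preserves all weight spaces, and acts on them at $q=1$ by signs $\varepsilon_\mu(a)$. These signs are multiplicative in both $a$ and $\mu$. We obtain homomorphisms
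$$\rho_{\lambda,\mu}:P\longrightarrow\{g\in GL_n(\mathbb Z[q^{\pm1}]):g\equiv1\bmod(q-1)\},\qquad a\mapsto\varepsilon_\mu(a)\,a|_{V(\lambda)_\mu}.$$

They separate the elements of $P$. Indeed, suppose they all kill $a$. Then $T_a(f_o)$ acts as $\varepsilon_{\alpha_o}(a)f_o$ on every $V(\lambda)$. By Lemma 5.2 and (11), $a=1$.

We conclude with the usual congruence argument, as in [Ma]. The subgroups $\{g\equiv1\bmod(q-1)^k\}$ form a central series of the target with trivial intersection. Its successive quotients embed in the additive group $M_n(\mathbb Z)$. So the target is residually torsion-free nilpotent. Its images modulo the ideals $(p,q-1)^k$ are finite $p$-groups, and they separate its elements. Both properties pass to $P$. Finally, residually torsion-free nilpotent groups are bi-orderable. ∎

## 8. Proof of Theorem D

### 8.1 Euclidean type

We may assume that $W$ is irreducible. It is then the Weyl group of an untwisted affine matrix $C$, with null root $\delta$. Let $\bar U=U/(K_\delta-1)$ be the quantum loop algebra. The group $\mathbb Z^I/\mathbb Z\delta$ is torsion-free, and no simple root vanishes in it. So the argument of §5 applies unchanged and shows that $A$ acts faithfully on $\bar U$.

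Finite-dimensional integrable modules separate the elements of $\bar U$. We recall the argument. A nonzero element can be rescaled to have nonzero specialization at $q=1$ in $U(L\mathfrak g)$, where $L\mathfrak g$ is the loop algebra. Take a fundamental module with its integral form [Kas], and twist it by $e_0\mapsto ze_0$, $f_0\mapsto z^{-1}f_0$ for $z\in\mathbb Q^\times$. The common kernel in $L\mathfrak g$ of the specialized modules is a proper graded ideal, hence zero. The common annihilator of their tensor products is a coideal of $U(L\mathfrak g)$ without nonzero primitive elements, hence also zero.

Every $a\ne1$ therefore acts nontrivially on some finite-dimensional module. Finitely generated linear groups are residually finite by Mal'cev's theorem, so $A$ is residually finite.

### 8.2 Hyperbolic polygons

Since $W$ is residually finite, it suffices to detect a given $1\neq g\in P$ in a finite quotient of a finite-index subgroup of $A$.

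Let $\mathcal S$ be the cover of the presentation complex of $A$ with fundamental group $P$. Its vertices are the chambers of the tiling of $\mathbb H^2$. Adjacent chambers are joined by two opposite directed edges. Around each vertex of the tiling, the two shortest directed paths from a chamber to the opposite chamber bound a 2-cell.

A *labelling* in a group $Q$ assigns elements of $Q$ to the edges so that these pairs of paths have equal products. A labelling invariant under $W'\le W$ defines a homomorphism to $Q$ from the preimage of $W'$ in $A$.

The elements $a\sigma_s^2a^{-1}$ are the *meridians*, and each belongs to a wall. They generate $P$. The 2-cells along a wall show that its meridians are conjugate in $P$.

**Step 1. There is a homomorphism $\varphi:P\to Q$ to a finite group, with $\varphi(g)\ne1$, that kills the meridians of all walls outside a finite set $\Omega$.**

For each wall, the signed number of edges crossing it defines a homomorphism $P\to\mathbb Z$. If one of these is nonzero on $g$, reduce it modulo a large integer.

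Otherwise $g\in[P,P]$. Choose $\rho=\rho_{\lambda,\mu}$ with $\rho(g)\neq1$. The matrix $\rho(g)$ has determinant $1$ and is congruent to $1$ modulo $q-1$, so it is not scalar.

Consider a meridian $a\sigma_s^2a^{-1}$ and the roots $\alpha=a(\alpha_i)$ with $\pi(i)=s$. The operator $\sigma_i^2$ is scalar on any weight space killed by $e_i$ or by $f_i$. So the meridian acts on $V(\lambda)_\mu$ by a scalar unless both $\mu+\alpha$ and $\mu-\alpha$ are weights for one such $\alpha$. Only finitely many roots satisfy $\mu\pm\alpha\le\lambda$, and $\mathsf p(\alpha)$ determines the wall.

Now reduce $\rho$ modulo a finite-index ideal for which $\rho(g)$ stays nonscalar, and divide by scalars.

**Step 2. Normalizing the labelling.**

Represent $\varphi$ by a labelling $\ell$. The lines in $\Omega$ cut $\mathbb H^2$ into finitely many convex regions. A loop inside one region is a product of meridians killed by $\varphi$ and their inverses. We may therefore arrange that $\ell=1$ on all edges not crossing $\Omega$.

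The 2-cell relations then make the labels constant along each segment of a line of $\Omega$ between crossing points. Such a segment carries a pair $(x,y)\in Q^2$, one label for each crossing direction. The product $xy$ is conjugate to the image of a meridian of that line.

Let $\mathcal G$ be the finite set of functions from the regions to $Q$. Each $\gamma\in\mathcal G$ gives a new labelling $\ell^\gamma$, by
$$(x,y)\longmapsto(\gamma_L^{-1}x\gamma_R,\ \gamma_R^{-1}y\gamma_L),$$
where $L$ and $R$ are the two adjacent regions.

Orient each $\omega\in\Omega$. Let $e_\omega^\pm(\gamma)$ be the pairs that $\ell^\gamma$ assigns to its two ends. The maps $e_\omega^+$ and $e_\omega^-$ have the same image, namely all pairs whose product lies in the meridian's conjugacy class. Each has fibres of constant size. So there is a permutation $\pi_\omega$ of $\mathcal G$ with
$$e^+_\omega(\gamma)=e^-_\omega(\pi_\omega\gamma).\tag{15}$$

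**Step 3. Gluing copies.**

Choose a closed disc $B$ that meets all lines of $\Omega$. Take it large enough to contain all their crossing points and all chambers visited by a loop representing $g$.

By cocompactness, each $\omega$ is the axis of a translation $t_\omega\in W$ in the positive direction. By discreteness, distinct axes have no common endpoint. After passing to high powers, the $t_\omega$ freely generate a Schottky group $\Gamma$. It has a fundamental domain $\mathcal D\supset B$ which each $\omega$ leaves through the two sides paired by $t_\omega$.

Let $\Gamma$ act on $\mathcal G$ on the right, with $t_\omega$ acting as $\pi_\omega$. Let $\Gamma_1$ be the stabilizer of the constant function $1$. For each $k\in\Gamma$, label the lines $k\omega$ inside $k\mathcal D$ by the translate of $\ell^{1\cdot k}$. By (15), these labels agree across the sides of the domains.

Giving all other edges the label $1$, we obtain a $\Gamma_1$-invariant labelling. It agrees with $\ell$ on $B$ and is supported on
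$$Y=\Gamma\cdot\Big(B\cup\bigcup_{\omega\in\Omega}\omega\Big).$$

**Step 4. Passing to finite index.**

We have $Y=\Gamma_1K$ for some compact set $K$. Only finitely many $w\in W$ satisfy $wK\cap K\ne\emptyset$. Finitely generated subgroups of $W$ are separable, by Scott's theorem [Sc]. So some finite-index subgroup $W'\supseteq\Gamma_1$ excludes all such $w$ that lie outside $\Gamma_1$.

The translates $wY$, for $w\in W'/\Gamma_1$, are then pairwise disjoint. Label each by translation, and label all remaining edges by $1$. Each vertex of the tiling lies in at most one translate, so all 2-cell relations hold. This labelling is $W'$-invariant and agrees with $\ell$ on $B$. The corresponding homomorphism to $Q$ does not kill $g$. Hence $A$ is residually finite.

Finally, a rank-three Coxeter group with finite labels is finite, Euclidean, or a compact hyperbolic triangle group. The finite case follows from Theorem C. Artin groups of smaller rank, and three-generator groups with an infinite label, were already known to be residually finite; see [J]. This proves Theorem D. ∎
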